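\documentclass[reqno,11pt]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\newtheorem{mainthm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}

\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Res}{Res}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}

\begin{document}

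\title[Lindemann--Weierstrass inequalities]{Lindemann--Weierstrass inequalities without complex multiplication}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\wp$ and $\zeta$ be the Weierstrass functions of a lattice with algebraic invariants, and let $\alpha_1,\dots,\alpha_n$ be algebraic numbers that are linearly independent over $\Q$. In the absence of complex multiplication, the generalized period conjecture predicts that the $2n$ numbers $\wp(\alpha_i)$, $\zeta(\alpha_i)$ are algebraically independent, while the classical lower bound for their transcendence degree is $n/2$. We prove that at least $n$ of them are algebraically independent. More generally, we establish the inequality of Lindemann and Weierstrass for the universal vector extension of any abelian variety over $\Qb$. The main step is to carry out Gelfond's method on division points, controlling all their conjugates at once. As an application, the conclusion of the elliptic Lindemann--Weierstrass conjecture holds for a general function $a(\wp)+b(\wp)\zeta$. For $\wp$ itself it remains open.
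\end{abstract}

\maketitle

\section{Introduction}

All number fields are taken inside $\C$, and $\Qb$ is their union. If $x$ is a complex point of a variety over $\Qb$, we write $\trdeg(x)$ for the transcendence degree of the field generated by its coordinates.
\medskip

\paragraph{\textbf{Values at algebraic points.}}
Let $\alpha_1,\dots,\alpha_n\in\Qb$ be linearly independent over $\Q$. The theorem of Lindemann and Weierstrass is the inequality
\begin{equation}\label{E:LW}
\trdeg\,(e^{\alpha_1},\dots,e^{\alpha_n})\geq n.
\end{equation}
Let $\wp$ and $\zeta$ be the Weierstrass functions of an elliptic curve $E$ with algebraic invariants $g_2,g_3$, and suppose that the $\alpha_i$ are linearly independent over $\End(E)$. The \emph{elliptic Lindemann--Weierstrass conjecture} asserts that the numbers $\wp(\alpha_i)$ are algebraically independent. Andr\'e's generalized period conjecture predicts the same for the $2n$ numbers $\wp(\alpha_i),\zeta(\alpha_i)$; see \cite[Conj.~2.3]{BW}. The classical results are as follows.
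\begin{enumerate}[(a)]
\item Each $\wp(\alpha_i)$ is transcendental, by Schneider \cite{Schneider}.
\item If $E$ has complex multiplication, the $\wp(\alpha_i)$ are algebraically independent. This is due to Philippon \cite{PhLW} and W\"ustholz \cite{Wu}, after work of Chudnovsky \cite{Chud}. The preprint \cite{Bertolin} studies their independence from values of the exponential function, again with complex multiplication.
\item For arbitrary $E$, the method of these authors shows that at least $n/2$ of the $\wp(\alpha_i)$ are algebraically independent; see \cite{PhLW}.
\end{enumerate}
For curves without complex multiplication, we know of no improvement of the factor $1/2$ in (c), even when the numbers $\zeta(\alpha_i)$ are included. The proof of Schanuel's conjecture recently announced by OpenAI concerns the usual exponential function. We are not aware of an elliptic counterpart, and we do not use it.
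\medskip

\paragraph{\textbf{Elliptic curves without complex multiplication.}}
Our first result doubles the known bound for the field generated by the values of $\wp$ and $\zeta$.

\begin{mainthm}[Theorem~\ref{T:elliptic}]\label{T:main-elliptic}
Assume that $g_2$ and $g_3$ are algebraic, and let $\alpha_1,\dots,\alpha_n\in\Qb$ be linearly independent over $\Q$. Then at least $n$ of the numbers
\[
\wp(\alpha_1),\ \zeta(\alpha_1),\ \dots,\ \wp(\alpha_n),\ \zeta(\alpha_n)
\]
are algebraically independent.
\end{mainthm}

One can arrange for each point to contribute exactly one number, as in the elliptic Lindemann--Weierstrass conjecture.

\begin{mainthm}[Corollary~\ref{C:transversal}]\label{T:main-transversal}
Under the assumptions of Theorem~\ref{T:main-elliptic}:
\begin{enumerate}[(i)]
\item there are $f_1,\dots,f_n\in\{\wp,\zeta\}$ such that $f_1(\alpha_1),\dots,f_n(\alpha_n)$ are algebraically independent;
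\item for $(a,b)$ in a dense Zariski open set of pairs of polynomials of degree at most $n$ over $\Qb$, the values of $a(\wp)+b(\wp)\zeta$ at $\alpha_1,\dots,\alpha_n$ are algebraically independent.
\end{enumerate}
\end{mainthm}

These theorems fall short of the two conjectures above. We cannot take every $f_i$ to be $\wp$, and the expected transcendence degree in Theorem~\ref{T:main-elliptic} is $2n$ if $\End(E)=\mathbb{Z}$. Remark~\ref{R:limits} indicates where the method stops.
\medskip

\paragraph{\textbf{Vector extensions of abelian varieties.}}
The functions $\wp$ and $\zeta$ parametrize a one-parameter subgroup of the universal vector extension $E^\natural$ of $E$. Theorem~\ref{T:main-elliptic} is thus a special case of the following statement, which involves no assumption on endomorphisms.

\begin{mainthm}[Theorem~\ref{T:general}]\label{T:main}
Let $G$ be an extension over $\Qb$ of an abelian variety $A\neq0$ by a vector group, with no non-zero homomorphism to $\Ga$. Let $u\in\Lie G$ be an algebraic vector whose image in $\Lie A$ is tangent to no proper abelian subvariety. If $\alpha_1,\dots,\alpha_n\in\Qb$ are linearly independent over $\Q$, then
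\[
\trdeg\,\big(\exp_G(\alpha_1u),\dots,\exp_G(\alpha_nu)\big)\ \geq\ \frac{\dim G}{2\dim A}\,n.
\]
\end{mainthm}

For $G=A$ this is the bound $n/2$ of \cite{PhLW}. For the universal vector extension $G=A^\natural$ the right-hand side is $n$, as in \eqref{E:LW}. Corollary~\ref{C:RM} gives a consequence for abelian varieties with real multiplication.
\medskip

\paragraph{\textbf{Division points.}}
Let $\theta\in G^n(\C)$ be the point in Theorem~\ref{T:main}. The classical proof of (c) evaluates an auxiliary function at the combinations $m\cdot\theta$ with $0\leq m_i\leq N$. Their coordinates have degree about $N^2$ in those of $\theta$, which accounts for the factor $1/2$. We use instead all the points $Q$ with $NQ=m\cdot\theta$. Counted per conjugate, these have bounded degree in $\theta$ (Proposition~\ref{P:division}). They are $N^{2\dim A}$ times more numerous, so the auxiliary polynomial must have degree about $N^{2\dim A/\dim G}$ on $G$. For an abelian variety nothing is gained, but on $A^\natural$ this degree is only $N$. Moreover, every such $Q$ lies on a torsion translate of the one-parameter subgroup. All conjugates of the values of the auxiliary function are therefore small, and we can take traces rather than norms.

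The other ingredients are borrowed. The choice of parameters, with a very large order of derivation and a small degree in $\theta$, is that of \cite{Chud,PhLW,Wu}. We use Philippon's zero estimate \cite{PhZero} and criterion \cite{PhCrit}, the device of Baker, Coates and Anderson for derivatives, and Chudnovsky's device of differentiating the coefficients of the auxiliary polynomial, as in \cite{Diaz}. Division points are familiar from Kummer descent in Baker's method. The comparison between functions on $E^\natural$ and functions on torsion points is the subject of Mochizuki's Hodge--Arakelov theory \cite{Mochizuki}, of which we need no result.
\medskip

\paragraph{\textbf{Outline.}}
The geometric preliminaries are in \S\ref{S:vector} and \S\ref{S:division}. The auxiliary polynomial is constructed and estimated in \S\ref{S:auxiliary}. We prove Theorem~\ref{T:main} in \S\ref{S:proof} and deduce Theorems~\ref{T:main-elliptic} and~\ref{T:main-transversal} in \S\ref{S:applications}.

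\section{Vector extensions of abelian varieties}\label{S:vector}

\subsection{The torsion exponent}

\begin{defn}[Anti-affine vector extensions]
A \emph{vector extension} of an abelian variety $A$ over a subfield of $\C$ is a commutative algebraic group $G$ with an exact sequence
\[
0\longrightarrow V\longrightarrow G\stackrel{\pi}{\longrightarrow}A\longrightarrow0,
\]
where $V$ is a vector group. It is \emph{anti-affine} if $G_\C$ has no non-zero homomorphism to $\Ga$. If $G$ is anti-affine and non-zero, its \emph{torsion exponent} is
\[
\kappa(G):=\frac{2\dim A}{\dim G}.
\]
We call $G$ \emph{semi-stable} if $\kappa(G_\C/H)\geq\kappa(G)$ for all connected algebraic subgroups $H\subsetneq G_\C$.
\end{defn}

This makes sense because a quotient of an anti-affine vector extension is again one. As $V$ is uniquely divisible, multiplication by $N$ on $G$ is finite \'etale and $G[N]\simeq A[N]$. Hence $G[N]$ has order $N^{\kappa(G)\dim G}$.

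\begin{ex}
An abelian variety has torsion exponent $2$. Its universal vector extension is anti-affine of twice the dimension (see, e.g., \cite{Brion}), and so has torsion exponent $1$.
\end{ex}

\begin{lem}\label{L:semistable}
Every non-zero anti-affine vector extension $G$ over $\Qb$ has a non-zero semi-stable quotient $G_1$ over $\Qb$ with $\kappa(G_1)\leq\kappa(G)$.
\end{lem}
\begin{proof}
Choose a non-zero quotient $G_1$ over $\Qb$ with $\kappa(G_1)$ minimal. Let $H\subsetneq G_{1,\C}$ be a connected subgroup, and let $H_0$ be the Zariski closure of its torsion points. Then $H_0$ is defined over $\Qb$. Since $H$ is a vector extension of its image in the abelian quotient of $G_1$, the groups $H$ and $H_0$ have the same image there. Thus $G_1/H$ and $G_1/H_0$ are vector extensions of the same abelian variety, and
$\kappa(G_1/H)\geq\kappa(G_1/H_0)\geq\kappa(G_1)$.
\end{proof}

\begin{lem}\label{L:dense}
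Let $G$ be anti-affine and let $\varphi\colon\C\to G(\C)$ be a one-parameter subgroup whose image in $A$ is Zariski dense. Then the graph of $\varphi$ is Zariski dense in $\Ga\times G$.
\end{lem}
\begin{proof}
The quotient of $G$ by the closure of $\varphi(\C)$ is a quotient of $V$, hence zero. So the closure of the graph is a subgroup that maps onto both factors. If it were proper, its intersection with $\Ga$ would be trivial, and it would be the graph of a non-zero homomorphism $G\to\Ga$.
\end{proof}

\subsection{Sections of bounded degree}\label{SS:sections}
The map $\pi$ is a bundle of affine spaces of dimension $v=\dim V$. Let $\cF_b\subset\pi_*\cO_G$ be the sheaf of functions of degree at most $b$ on the fibers. It equals $\operatorname{Sym}^b\cF_1$ and is a successive extension of trivial bundles. For a line bundle $M$ on $A$, put
\[
\Gamma_G(M,b):=H^0(A,M\otimes\cF_b)\subset H^0(G,\pi^*M).
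\]
Degrees add under products and do not increase under pull-back by homomorphisms. If $M$ is ample, it has no higher cohomology \cite[\S16]{Mumford}, so that
\begin{equation}\label{E:dimension}
\dim\Gamma_G(M,b)=\chi(M)\binom{b+v}{v}.
\end{equation}
The same holds when $A$ is replaced by a possibly disconnected subgroup of an abelian variety.

From now on, $G$ is defined over a number field $k$, and $g=\dim A$, $d=\dim G$. Fix a symmetric very ample line bundle $L$ on $A$ such that a basis $X=(X_0,\dots,X_e)$ of $\Gamma_G(L,1)$ embeds $G$ in $\PP^e$. In this embedding, $\exp_G$ is given by entire functions without common zeros that are bounded by $\exp(O(1+|w|^2))$ at $w\in\Lie G_\C$; cf.\ \cite{Serre}. Indeed, for a hermitian metric on $L$ the norm of $X_i(\exp_Gw)$ is $O(1+|w|)$, and the pull-back of $L$ to $\Lie A_\C$ has a holomorphic frame whose norm has logarithm $O(1+|w|^2)$.

\subsection{Derivatives along a one-parameter subgroup}
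Let $u\in\Lie G$ be defined over $k$, and put $\varphi(w)=\exp_G(wu)$. Let $(\sigma_j)_{j\in J}$ be a basis of $H^0(A,L)$, containing an element $\sigma_0$ with $\sigma_0(0)\neq0$. Since $L$ is symmetric, the tensor product of its pull-backs under the sum and difference maps is $L^2\boxtimes L^2$. By the K\"unneth formula there are identities
\[
X_i(Q+Q')\,\sigma_j(Q-Q')=\sum_l a_{ijl}(Q)\,b_l(Q'),\qquad a_{ijl},\,b_l\in\Gamma_G(L^2,1).
\]
Put $f_l=(b_l/\sigma_0^2)\circ\varphi\in k[[w]]$ and $X^{(j)}_i(w)=\sum_l a_{ijl}f_l(w)$.

\begin{defn}[The operators $\Delta_{j,t}$]
Let $W\in\C[Z,X]$ be homogeneous of degree $D$ in $X$, and let $z\in\C$. We define $\Delta_{j,t}W(z)\in\Gamma_G(L^{2D},D)\otimes_k\C$ by
\[
W\big(z+w,X^{(j)}(w)\big)=\sum_{t\geq0}\Delta_{j,t}W(z)\,\frac{w^t}{t!}.
\]
\end{defn}

The space containing $\Delta_{j,t}W(z)$ does not depend on $t$. Let $Q\in G(\C)$, trivialize the fiber of $L$ at $\pi(Q)$, and let $\Theta(w)$ be a holomorphic system of homogeneous coordinates for $Q+\varphi(w)$. Then
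\begin{equation}\label{E:generating}
\sum_{t\geq0}\Delta_{j,t}W(z)(Q)\,\frac{w^t}{t!}=h_j(w)^D\,W\big(z+w,\Theta(w)\big).
\end{equation}
Here $h_j$ is holomorphic near $0$ and independent of $W$, and $h_j(0)\neq0$ if $\sigma_j(Q)\neq0$. In particular, $W$ vanishes to order at least $T$ at $(z,Q)$ along the graph of $\varphi$ if and only if $\Delta_{j,t}W(z)(Q)=0$ for all $j$ and all $t<T$.

We say that a finite family of elements of $k$ has \emph{size} at most $h$ if some positive integer at most $\exp h$ multiplies them into algebraic integers whose conjugates are bounded by $\exp h$.

\begin{lem}\label{L:size}
Fix $D$, an element $z\in k$ and a basis of $\Gamma_G(L^{2D},D)$. The coordinates of the sections $\Delta_{j,t}(Z^aX^\lambda)(z)$, for $a\leq a_0$ and $|\lambda|=D$, have size at most $\log t!+O(a_0+t+1)$, with a constant independent of $a_0$ and $t$.
\end{lem}
\begin{proof}
The ring of functions on the affine open set $\{\sigma_0\neq0\}$ of $G$ is finitely generated over $k$ and stable under the invariant derivation defined by $u$. So the $f_l$ are among the components of a solution of a polynomial differential system over $k$, with initial values in $k$. It follows that the derivatives $f_l^{(t)}(0)$ have denominators dividing $b^{t+1}$, and conjugates bounded by $b^{t+1}t!$, for a fixed integer $b$. Leibniz's rule gives the lemma.
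\end{proof}

\section{Division points}\label{S:division}

Fix $n\geq1$ and let $\cL=L^{\boxtimes n}$, a very ample line bundle on $A^n$. Let $N\geq1$ and $I=\{0,\dots,N\}^n$. For $m\in I$ and $x$ in $G^n$ or $A^n$, write $m\cdot x=\sum m_ix_i$.

\begin{defn}[The division covers]
For $m\in I$, put
\[
G^{(m)}=\{(x,Q)\in G^n\times G: NQ=m\cdot x\},\qquad A^{(m)}=\{(x,Q)\in A^n\times A: NQ=m\cdot x\}.
\]
In both cases $p$ denotes the first projection. We let $\cM$ be the pull-back of $L$ to $A^{(m)}$ under the second projection and, for $D\geq1$, we set
\[
H_m:=\Gamma_{G^{(m)}}\big(p^*\cL^D\otimes\cM^{2D},\,2D\big).
\]
\end{defn}

The maps $p$ are finite \'etale of degree $N^{2g}$, and $G^{(m)}=A^{(m)}\times_{A^n}G^n$ is an extension of $A^{(m)}$ by $V^n$. All these objects are defined over $k$, whatever the value of $N$.

\begin{prop}\label{P:division}
Let $m\in I$ and $D'=(2n+1)D+gn+1$.
\begin{enumerate}[(i)]
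\item We have $\dim H_m\leq c_0N^{2g}D^{dn}$, with $c_0$ independent of $N$, $D$ and $m$.
\item There are finitely many $k$-linear maps $\tr_\nu\colon H_m\to\Gamma_{G^n}(\cL^{D'},D')$ with the following property. For $x\in G^n(\C)$, the values $\tr_\nu(s)(x)$ depend linearly on the restriction of $s$ to $p^{-1}(x)$, and they all vanish only if this restriction is zero.
\end{enumerate}
\end{prop}
\begin{proof}
We first show that
\begin{equation}\label{E:nef}
p^*\cL^n\otimes\cM^{-1}\ \text{ is nef on }A^{(m)}.
\end{equation}
This bundle comes from $A^n\times A$, so it suffices to work on the identity component of $A^{(m)}$. By the theorem of the cube, $f\mapsto f^*L$ is a quadratic map from homomorphisms with target $A$ to numerical classes. Lagrange's identity therefore gives, in additive notation,
\[
\Big(\sum_i m_i^2\Big)p^*\cL-N^2\cM\equiv\Big(\sum_i m_i^2\Big)\sum_i x_i^*L-(m\cdot x)^*L\equiv\sum_{i<j}(m_jx_i-m_ix_j)^*L.
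\]
The right-hand side is nef and $\sum m_i^2\leq nN^2$, whence \eqref{E:nef}.

$(i)$ The bundle $p^*\cL^D\otimes\cM^{2D}$ is ample, and by \eqref{E:nef} the bundle $p^*\cL^{(2n+1)D}$ is its tensor product with a nef bundle. By Riemann--Roch,
\[
\chi\big(p^*\cL^D\otimes\cM^{2D}\big)\leq\chi\big(p^*\cL^{(2n+1)D}\big)=N^{2g}\big((2n+1)D\big)^{gn}\chi(\cL).
\]
We conclude by \eqref{E:dimension}, since $V^n$ has dimension $(d-g)n$.

$(ii)$ Let $\cN=p^*\cL^{2nD+gn+1}\otimes\cM^{-2D}$ and let $\nu$ run through a basis of $H^0(A^{(m)},\cN)$. Define $\tr_\nu(s)$ to be the trace of $s\nu$ along $G^{(m)}\to G^n$. It is a section of $\cL^{D'}$. It has degree at most $2D\leq D'$ on the fibers, because the sheaves $\cF_b$ of $G^{(m)}$ are the pull-backs of those of $G^n$.

Let $\bar x$ be the image of $x$ in $A^n$. The value $\tr_\nu(s)(x)$ is the sum of the values of $s\nu$ on $p^{-1}(x)$, and $p^{-1}(x)$ maps bijectively to $p^{-1}(\bar x)$. It is thus enough to show that sections of $\cN$ over $\C$ can take arbitrary values on $p^{-1}(\bar x)$. Choose $gn$ sections of $\cL$ whose common zero scheme $Y$ is finite and contains $\bar x$. The Koszul complex of their pull-backs resolves $\cN\otimes\mathcal I_{p^{-1}Y}$ by sums of bundles $\cN\otimes p^*\cL^{-i}$ with $1\leq i\leq gn$. These are ample by \eqref{E:nef}, hence have no higher cohomology. Therefore $H^1(\cN\otimes\mathcal I_{p^{-1}Y})=0$, and restriction to the finite scheme $p^{-1}Y\supseteq p^{-1}(\bar x)$ is surjective.
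\end{proof}

\section{The auxiliary polynomial}\label{S:auxiliary}

In this section, $G$ is anti-affine and semi-stable, with torsion exponent $\kappa=2g/d$, and $\pi\circ\varphi$ has Zariski dense image. We fix $\alpha_1,\dots,\alpha_n\in k$, linearly independent over $\Q$, and put
\[
\theta=\big(\varphi(\alpha_1),\dots,\varphi(\alpha_n)\big)\in G^n(\C).
\]

\subsection{Coordinates and parameters}
Choose $\ell=\sigma_{j_1}\boxtimes\dots\boxtimes\sigma_{j_n}\in H^0(A^n,\cL)$ not vanishing at $\theta$, and let $U$ be the affine open subset $\{\ell\neq0\}$ of $G^n$. Among the functions $(X_i/\sigma_{j_l})(x_l)$ we can select local coordinates $y=(y_1,\dots,y_{dn})$ at $\theta$. They belong to $\ell^{-1}\Gamma_{G^n}(\cL,1)$.

The bundle $\cL\otimes\cF_1$ on $A^n$ is ample, being a successive extension of copies of $\cL$. Hence the ring $\bigoplus_a\Gamma_{G^n}(\cL^a,a)$ is finitely generated. Dividing homogeneous generators by the corresponding powers of $\ell$, we get a closed embedding $\xi=(\xi_1,\dots,\xi_q)\colon U\to\mathbb A^q$ over $k$ such that
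\begin{equation}\label{E:polynomials}
\text{every element of }\ell^{-a}\Gamma_{G^n}(\cL^a,a)\text{ is a polynomial of degree at most }a\text{ in }\xi.
\end{equation}

There are two parameters: a positive multiple $N$ of $2(d+1)$, and an integer $T$, always assumed large in terms of $N$. The constants $\gamma,c,c',c_1,c_2,\dots$ depend on neither. The constants implied by $O_N$ may depend on $N$, but not on $T$. Put
\[
D=\lceil\gamma N^\kappa\rceil,\qquad D_0=\tfrac12N^nT,\qquad z_m=\tfrac1N\textstyle\sum_i m_i\alpha_i\quad(m\in I),
\]
where $\gamma\geq1$ is chosen in Proposition~\ref{P:siegel}. The numbers $z_m$ are pairwise distinct. For each $N$ we fix $k$-bases of the spaces $H_m$.

Fix monomials $X^\lambda$, $\lambda\in\Lambda$, forming a basis of the degree $D$ part of the homogeneous coordinate ring of $G$. There are at least $D^d/d!$ of them. We call a polynomial \emph{admissible} if it is a complex linear combination of the $Z^aX^\lambda$ with $a<D_0$ and $\lambda\in\Lambda$. A non-zero admissible polynomial does not vanish identically on $\Ga\times G$.

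\subsection{The construction}
We consider polynomials
\[
P=\sum_{a<D_0}\sum_{\lambda\in\Lambda}p_{a\lambda}(y)\,Z^aX^\lambda,\qquad p_{a\lambda}\in k[y],\quad\deg p_{a\lambda}\leq D.
\]
For $x\in U(\C)$, let $P_x$ be the admissible polynomial obtained by evaluating $y$ at $x$. The formula
\begin{equation}\label{E:sections}
s_{m,j,t}(P)(x,Q)=\ell(x)^D\,\Delta_{j,t}P_x(z_m)(Q)
\end{equation}
defines an element $s_{m,j,t}(P)$ of $H_m$, since $\ell^Dp_{a\lambda}(y)$ lies in $\Gamma_{G^n}(\cL^D,D)$. By Lemma~\ref{L:size}, the matrix of the linear map $s_{m,j,t}$, with respect to the monomial basis and the chosen basis of $H_m$, has size at most
\begin{equation}\label{E:size}
\log t!+O_N(T+t).
\end{equation}

\begin{prop}\label{P:siegel}
If $\gamma$ is large enough, there is a non-zero $P$ as above, with integral coefficients of size at most $T\log T+O_N(T)$, such that $s_{m,j,t}(P)=0$ for all $m\in I$, $j\in J$ and $t<T$.
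\end{prop}
\begin{proof}
Since $\kappa d=2g$, the number of unknown coefficients is at least
\[
D_0\cdot\frac{D^d}{d!}\cdot\frac{D^{dn}}{(dn)!}\ \geq\ \frac{\gamma^d}{2\,d!\,(dn)!}\,TN^{n+2g}D^{dn}.
\]
By Proposition~\ref{P:division}$(i)$, the number of linear equations over $k$ is at most $2^n|J|c_0\,TN^{n+2g}D^{dn}$. We fix $\gamma$, independently of $N$ and $T$, so that the first number is at least twice the second. Siegel's lemma over $k$ \cite[Ch.~I]{Lang} and \eqref{E:size} give the result.
\end{proof}

\subsection{The zero estimate}
For a subvariety $H$ of $\Ga\times G$, let $\mathcal H(H)$ be the degree of its closure in $\PP^1\times\PP^e$ with respect to $\cO(D_0,D)$. By Lemma~\ref{L:dense}, no proper algebraic subgroup contains the graph of $\varphi$. Philippon's theorem then takes the following form.

\begin{thm}[Philippon {\cite[Thm.~2.1]{PhZero}}]\label{T:zero}
Let $\Sigma$ be a finite subset of $(\Ga\times G)(\C)$ containing $0$, and let $T_1\geq0$ be an integer. Suppose that a non-zero admissible polynomial vanishes to order greater than $(d+1)T_1$, along the graph of $\varphi$, at every sum of $d+1$ elements of $\Sigma$. Then there is a connected algebraic subgroup $H\subsetneq(\Ga\times G)_\C$ with
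\[
(T_1+1)\cdot\big|(\Sigma+H)/H\big|\cdot\mathcal H(H)\leq c\,D_0D^d,
\]
where $c$ depends only on the embedded group $G$.
\end{thm}

\begin{prop}\label{P:zero}
There is an integer $c_1\geq1$ with the following property. For every $x\in G^n(\C)$ and every non-zero admissible $W$, there exist $m\in I$, $j\in J$, $t\leq c_1T$ and a point $Q$ with $NQ=m\cdot x$ such that $\Delta_{j,t}W(z_m)(Q)\neq0$.
\end{prop}
\begin{proof}
Suppose that all these values vanish for $t\leq(d+1)T_1$. We apply Theorem~\ref{T:zero} to
\[
\Sigma=\big\{(z_m,Q):\ 0\leq m_i\leq N/(d+1),\ NQ=m\cdot x\big\}
\]
and obtain a subgroup $H$. Let $H_0=H\cap(\{0\}\times G)$. It is connected, because $H/H_0$ is either zero or $\Ga$, which is simply connected. Let $d'$ be the dimension of $G'=G/H_0$. As $H_0$ is divisible, $G[N]$ maps onto $G'[N]$, and by semi-stability $|G'[N]|\geq N^{\kappa d'}$. Note that $\Sigma$ is stable under translation by $\{0\}\times G[N]$.

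If $H=H_0$, then $\mathcal H(H)\geq D^{d-d'}$, and points with different first coordinates are distinct modulo $H$. Hence
\[
T_1\Big(\frac N{d+1}\Big)^nN^{\kappa d'}\leq c\,D_0D^{d'}\leq c\,(2\gamma)^d\,TN^nN^{\kappa d'}.
\]
If $H$ maps onto $\Ga$, then $\mathcal H(H)\geq D_0D^{d-d'}$, and so
\[
T_1N^{\kappa d'}\leq c\,D^{d'}\leq c\,(2\gamma)^dN^{\kappa d'}.
\]
In both cases $T_1<c'T$ for an integer $c'$. We may take $c_1=(d+1)c'$.
\end{proof}

\subsection{Extrapolation on the torsion translates}
The solutions of $NQ=m\cdot\theta$ are the points $Q_{m,\varepsilon}=\varphi(z_m)+\varepsilon$ with $\varepsilon\in G[N]$. For each $N$, we trivialize the fibers of $L$ at these finitely many points.

\begin{prop}\label{P:schwarz}
Let $W$ be admissible, with coefficients bounded by $\exp(3T\log T)$. Suppose that $|\Delta_{j,t}W(z_m)(Q_{m,\varepsilon})|\leq\eta$ for all $m,\varepsilon,j$ and all $t<T$. Then, for all $m,\varepsilon,j$ and all $t\leq c_1T$,
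\[
\big|\Delta_{j,t}W(z_m)(Q_{m,\varepsilon})\big|\leq t!\,e^{O_N(T)}\Big(\eta+\exp\big(-(\tfrac14N^n-3)T\log T\big)\Big).
\]
\end{prop}
\begin{proof}
Fix $\varepsilon$. Let $\Theta(z)$ be an entire system of homogeneous coordinates for $\varepsilon+\varphi(z)$ as in \S\ref{SS:sections}, and put $\Phi(z)=W(z,\Theta(z))$. On the circle $|z|=\sqrt T$ we have
\begin{equation}\label{E:growth}
|\Phi(z)|\leq T^{D_0/2}\exp\big(3T\log T+O_N(T)\big).
\end{equation}
For each $m$, apply \eqref{E:generating} with an index $j$ such that $h_j(0)\neq0$. The function $h_j^{-D}$ is holomorphic near $0$ and independent of $T$. Hence the Taylor coefficients of $\Phi$ at $z_m$ of order less than $T$ are bounded by $e^{O_N(T)}\eta$.

Let $\Pi(z)=\prod_{m\in I}(z-z_m)^T$, and let $|z|\leq1+\sum|\alpha_i|$. Hermite's interpolation formula reads
\[
\Phi(z)=\sum_{m\in I}\Res_{w=z_m}\frac{\Pi(w)-\Pi(z)}{(w-z)\Pi(w)}\,\Phi(w)+\frac1{2\pi i}\int_{|w|=\sqrt T}\frac{\Pi(z)\,\Phi(w)}{\Pi(w)(w-z)}\,dw.
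\]
In each residue we may replace $\Phi$ by its Taylor polynomial of degree $T-1$. Integrating on a small circle independent of $T$, we see that the sum is bounded by $e^{O_N(T)}\eta$. In the integral,
\[
|\Pi(z)/\Pi(w)|\leq e^{O_N(T)}\,T^{-|I|T/2}.
\]
Since $|I|T-D_0\geq N^nT/2$, the estimate \eqref{E:growth} bounds the integral by $\exp\big(-(\tfrac14N^n-3)T\log T+O_N(T)\big)$. We conclude by Cauchy's inequalities, applied to \eqref{E:generating} on a disc independent of $T$.
\end{proof}

\section{The Lindemann--Weierstrass inequality for vector extensions}\label{S:proof}

\subsection{Small polynomials without nearby common zeros}
We keep the setting of \S\ref{S:auxiliary}.

\begin{prop}\label{P:family}
There is a constant $c_2\geq1$ such that, for every $N$ and every $T\geq T_0(N)$, there is a finite family of non-zero polynomials $f$ in $q$ variables over $\cO_k$ with the following properties.
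\begin{enumerate}[(i)]
\item Each $f$ has degree at most $c_2N^\kappa$, and coefficients of size at most $c_2T\log T$.
\item Each $f$ satisfies $|f(\xi(\theta))|\leq\exp\big(-(\tfrac14N^n-c_2)T\log T\big)$.
\item The family has no common zero in the closed ball $\mathcal B\subset\C^q$ of center $\xi(\theta)$ and radius $\exp(-N^nT\log T)$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $P$ be given by Proposition~\ref{P:siegel}. For a multi-index $\beta$, write $P^\beta=\partial_y^\beta P$. Its coefficients have size at most $2T\log T$. For each $x\in U(\C)$ with $\xi(x)\in\mathcal B$, choose $\beta(x)$ of minimal length such that $P^{\beta(x)}_x\neq0$. Let $\mathfrak B$ be the set of multi-indices so obtained. It is finite, since they have length at most $D$.
\smallskip

\textit{Step 1: for $\beta=\beta(x)$ and $t<T$, the section $s_{m,j,t}(P^\beta)$ vanishes on $p^{-1}(x)$.}
As $T$ is large, $x$ is close to $\theta$, and $y$ is a system of local coordinates on $G^{(m)}$ at each point above $x$. Near such a point, the equation $s_{m,j,t}(P)=0$ reads $\sum p_{a\lambda}(y)\psi_{a\lambda}(y)=0$ for certain holomorphic functions $\psi_{a\lambda}$. Apply $\partial_y^\beta$. By minimality, all derivatives of the $p_{a\lambda}$ of order less than $|\beta|$ vanish at $y(x)$. So $\sum(\partial^\beta_yp_{a\lambda})\psi_{a\lambda}$ vanishes there, as claimed.
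\smallskip

\textit{Step 2: for $\beta\in\mathfrak B$ and $t\leq c_1T$, the section $s_{m,j,t}(P^\beta)$ is small on $p^{-1}(\theta)$.}
Suppose first that $t<T$, and write $\beta=\beta(x)$. By \eqref{E:size}, the coordinates of this section are bounded by $\exp(4T\log T)$. The covering $p$ is trivial over a neighborhood of $\theta$, and on each sheet the elements of our basis of $H_m$ are Lipschitz functions of $\xi$, with constant $O_N(1)$. By Step 1 and \eqref{E:sections}, the polynomial $W=P^\beta_\theta$ satisfies the assumptions of Proposition~\ref{P:schwarz} with
\[
\eta=\exp\big(-(N^n-6)T\log T\big).
\]
Since $N\geq4$, we have $N^n-6\geq\frac14N^n-3$. Hence, for all $t\leq c_1T$, the values of $s_{m,j,t}(P^\beta)$ on $p^{-1}(\theta)$ are bounded by
\[
\exp\big(-(\tfrac14N^n-c_1-4)T\log T\big).
\]

\textit{Step 3: the family.}
Consider the functions
\[
\ell^{-D'}\tr_\nu\big(s_{m,j,t}(P^\beta)\big),\qquad \beta\in\mathfrak B,\ m\in I,\ j\in J,\ t\leq c_1T,
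\]
for all the maps $\tr_\nu$ of Proposition~\ref{P:division}$(ii)$. By \eqref{E:polynomials}, we can write them as polynomials of degree at most $D'\leq cN^\kappa$ in $\xi$, through a $k$-linear map that depends only on $N$. We clear their denominators, add a fixed system of equations for $\xi(U)$ over $\cO_k$, and discard the zero polynomials. By \eqref{E:size}, the denominators and the conjugates of the resulting coefficients are at most $\exp(c'T\log T)$. This gives $(i)$. Property $(ii)$ follows from Step 2 and Proposition~\ref{P:division}$(ii)$.

A common zero in $\mathcal B$ would be of the form $\xi(x)$ with $x\in U(\C)$. Let $\beta=\beta(x)$. By Proposition~\ref{P:zero}, applied to $P_x^\beta$, one of the sections $s_{m,j,t}(P^\beta)$ with $t\leq c_1T$ is non-zero at a point above $x$. By Proposition~\ref{P:division}$(ii)$, one of its traces is non-zero at $x$. This proves $(iii)$.
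\end{proof}

\subsection{Conclusion of the proof}
We use the following consequence of Philippon's main criterion. Here $\|f\|$ is the largest absolute value of a coefficient of $f$.

\begin{thm}[Philippon {\cite[Thm.~2.11]{PhCrit}}]\label{T:criterion}
Let $k$ be a number field, $\omega\in\C^q$ and $r=\trdeg(\omega)$. There is a constant $C$ with the following property. Let $\delta,h,R,S$ be non-decreasing unbounded functions of an integer $T$, and put $\tau=\delta+h$. Assume that, for large $T$, the function $S/(\tau\delta^r)$ is non-decreasing and
\[
S(T)^{r+2}\geq C\,\tau(T+1)\,\delta(T+1)^r\big(S(T)^{r+1}+R(T+1)^{r+1}\big).
\]
Then it is impossible that there be, for every large $T$, a finite family of polynomials $f$ over $\cO_k$, of degree at most $\delta(T)$ and with coefficients of size at most $h(T)$, that satisfy $|f(\omega)|\leq e^{-S(T)}\|f\|$ and have no common zero within distance $e^{-R(T)}$ of $\omega$.
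\end{thm}

\begin{thm}\label{T:general}
Let $G$ be an anti-affine vector extension over $\Qb$ of an abelian variety $A\neq0$. Let $u\in\Lie G$ be an algebraic vector whose image in $\Lie A$ is tangent to no proper abelian subvariety, and let $\alpha_1,\dots,\alpha_n\in\Qb$ be linearly independent over $\Q$. Then the point $\theta=(\exp_G(\alpha_iu))_i$ satisfies $\trdeg(\theta)\geq n/\kappa(G)$.
\end{thm}
\begin{proof}
Passing to a non-zero quotient of $G$ preserves the assumptions and does not increase $\trdeg(\theta)$. By Lemma~\ref{L:semistable}, we may therefore assume that $G$ is semi-stable. Choose a number field $k$ over which all the data are defined. We are then in the setting of \S\ref{S:auxiliary}.

Suppose that $r=\trdeg(\theta)<n/\kappa$. Let $N=N(T)$ be a non-decreasing unbounded function, with values in the multiples of $2(d+1)$, which grows so slowly that for large $T$
\[
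T\geq T_0(N(T)),\qquad N(T+1)\leq2N(T),\qquad c_2N(T+1)^\kappa\leq\log T.
\]
Put
\[
\delta=c_2N^\kappa,\qquad\tau=2c_2T\log T,\qquad h=\tau-\delta,\qquad R=N^nT\log T,\qquad S=R/5.
\]
These functions are non-decreasing and unbounded for large $T$. The quotient $S/(\tau\delta^r)$ is a constant multiple of $N^{n-\kappa r}$, so it is non-decreasing and tends to infinity. Each of $\delta$, $\tau$ and $R$ changes by a bounded factor from $T$ to $T+1$. The inequality in Theorem~\ref{T:criterion} therefore holds for large $T$.

A non-zero algebraic integer has norm at least $1$ in absolute value, so the polynomials of Proposition~\ref{P:family} satisfy $\|f\|\geq\exp(-[k:\Q]c_2T\log T)$. Since $N$ tends to infinity, they also satisfy $|f(\xi(\theta))|\leq e^{-S}\|f\|$ for large $T$. Their existence contradicts Theorem~\ref{T:criterion} for $\omega=\xi(\theta)$.
\end{proof}

\section{Values of quasi-periodic functions at algebraic points}\label{S:applications}

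\subsection{The case of elliptic curves}

\begin{thm}\label{T:elliptic}
Let $\wp$ and $\zeta$ be the Weierstrass functions of a lattice with algebraic invariants, and let $\alpha_1,\dots,\alpha_n\in\Qb$ be linearly independent over $\Q$. Then
\[
\trdeg\,\big(\wp(\alpha_1),\zeta(\alpha_1),\dots,\wp(\alpha_n),\zeta(\alpha_n)\big)\geq n.
\]
\end{thm}
\begin{proof}
Non-zero periods are transcendental \cite{Schneider}, so these values are defined. In a suitable basis of $\Lie E^\natural$ and a suitable embedding in $\PP^4$, both defined over $\Qb$, the exponential map of $E^\natural$ is given, for $z$ outside the lattice, by
\[
(w,z)\longmapsto\big[\wp(z):\wp'(z):1:w+\zeta(z):(w+\zeta(z))\wp'(z)+2\wp(z)^2\big];
\]
see \cite[\S2]{BW}. Apply Theorem~\ref{T:general} with $G=E^\natural$, for which $\kappa(G)=1$, and with $u=(0,1)$. The result follows, as $\wp'(\alpha_i)$ is algebraic over $\Qb(\wp(\alpha_i))$.
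\end{proof}

\begin{cor}\label{C:transversal}
Under the assumptions of Theorem~\ref{T:elliptic}:
\begin{enumerate}[(i)]
\item there are $f_i\in\{\wp,\zeta\}$ such that $f_1(\alpha_1),\dots,f_n(\alpha_n)$ are algebraically independent;
\item for $(a,b)$ in a dense Zariski open set of pairs of polynomials of degree at most $n$ over $\Qb$, the values of $a(\wp)+b(\wp)\zeta$ at the $\alpha_i$ are algebraically independent.
\end{enumerate}
\end{cor}
\begin{proof}
Put $x_i=\wp(\alpha_i)$ and $y_i=\zeta(\alpha_i)$. Rado's theorem \cite{Rado} states that $n$ finite subsets of a matroid have an independent system of representatives if the union of any $l$ of them has rank at least $l$. By Theorem~\ref{T:elliptic}, applied to subfamilies of the $\alpha_i$, the sets $\{x_i,y_i\}$ satisfy this condition for algebraic independence. This proves $(i)$.

Let $K$ be the field generated over $\Qb$ by the $x_i$ and $y_i$. The values in $(ii)$ are algebraically independent if and only if
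\[
\bigwedge_{i=1}^n\Big(\big(a'(x_i)+b'(x_i)y_i\big)\,dx_i+b(x_i)\,dy_i\Big)\neq0\quad\text{in }\ \textstyle\bigwedge^n\Omega^1_{K/\Qb}.
\]
The left-hand side is a polynomial in the coefficients of $a$ and $b$. It suffices to show that this polynomial is non-zero, and for that we may give the coefficients values in $K$. The $x_i$ are distinct, since $\alpha_i\pm\alpha_j$ is not a period for $i\neq j$. By Lagrange interpolation we can thus prescribe first the $b(x_i)$ and then the $a'(x_i)$, so that the $i$-th factor becomes $d(f_i(\alpha_i))$. The wedge product is then non-zero by $(i)$.
\end{proof}

\subsection{Abelian varieties with endomorphisms}
Let $A\neq0$ be an abelian variety over $\Qb$, and let $F$ be a number field embedded in $\End(A)\otimes\Q$ as a unital subalgebra. By functoriality, $F$ acts on $\Lie A^\natural$.

\begin{cor}\label{C:RM}
Let $u\in\Lie A^\natural$ be an algebraic vector on which $F$ acts through an embedding $\iota\colon F\to\Qb$, and whose image in $\Lie A$ is tangent to no proper abelian subvariety. If $\alpha_1,\dots,\alpha_n\in\Qb$ are linearly independent over $\iota(F)$, then
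\[
\trdeg\,\big(\exp_{A^\natural}(\alpha_1u),\dots,\exp_{A^\natural}(\alpha_nu)\big)\geq n\,[F:\Q].
\]
In particular, if $F$ is totally real of degree $\dim A$, then $\trdeg(\exp_{A^\natural}u)\geq\dim A$.
\end{cor}
\begin{proof}
Let $(a_l)$ be a $\Q$-basis of $F$ contained in $\End(A)$. The numbers $\iota(a_l)\alpha_i$ are linearly independent over $\Q$, and $\exp(\iota(a_l)\alpha_iu)$ is the image of $\exp(\alpha_iu)$ under $a_l$. Apply Theorem~\ref{T:general} to these numbers.
\end{proof}

\begin{rmk}\label{R:limits}
When $[F:\Q]=2\dim A$, the bound in Corollary~\ref{C:RM} equals the dimension of $(A^\natural)^n$. So Theorem~\ref{T:general} cannot be improved for universal vector extensions without an assumption on $\End(A)$. Our argument makes no such assumption, and for this reason it cannot reach the conjectural value $2n$ in Theorem~\ref{T:elliptic}. If $\zeta$ is omitted, the auxiliary polynomial needs degree about $N^2$ to accommodate the $N^2$ points of $E[N]$, and one recovers the bound $n/2$.
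\end{rmk}

\end{document}
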